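\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\numberwithin{equation}{section}
\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}

\begin{document}
\title{Tetrahedra scissors congruent to a cube}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that, up to similarity, the tetrahedra scissors congruent to a cube consist of finitely many one-parameter families and finitely many sporadic examples. Consequently, the shapes of all tetrahedra which tile Euclidean space lie on finitely many algebraic curves.
\end{abstract}
\maketitle

\section{Introduction}

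A Euclidean tetrahedron is \emph{rectifiable} if it is scissors congruent to a cube. In \cite{hill}, Hill found three one-parameter families of rectifiable tetrahedra. Isolated examples were added by Sydler, Goldberg, Lenhard and others (see \cite{bol}), and further families were found by Chentouf and Sun \cite{cs}. The problem of classifying these tetrahedra raises the following question, which we answer affirmatively.

\begin{question}\label{Q}
Up to similarity, do the rectifiable tetrahedra form finitely many one-parameter families together with finitely many sporadic examples?
\end{question}

Let $\ell,\theta\in\R^6$ be the vectors of edge lengths and dihedral angles of a tetrahedron with labeled vertices, and put
\[
R=\{n\in\Q^6 : n\cdot\theta\in\pi\Q\}.
\]
By the theorems of Dehn \cite{dehn} and Sydler \cite{syd}, the tetrahedron is rectifiable if and only if $\sum\ell_e\otimes\theta_e$ vanishes in $\R\otimes_\Q(\R/\pi\Q)$. Equivalently, $\ell\in R_\R$.\footnote{For a subgroup or subspace $V$ of $\Q^6$, we write $V_\Q$, $V_\R$, $V_\C$ for its spans.} So the problem divides into six cases according to $\dim R$. The two extreme cases are known. The first was settled by Kedlaya, Kolpakov, Poonen and Rubinstein, and the second by Chentouf and Sun.

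\begin{theorem}[{\cite[Theorem 1.8]{kkpr}}]\label{KKPR}
Up to similarity and relabeling, the tetrahedra with $\dim R=6$ are $59$ sporadic ones and the members of two families, in each of which $\theta$ moves on a line.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{cs}}]
Up to similarity, there are only finitely many rectifiable tetrahedra with $\dim R=1$.
\end{theorem}

To our knowledge, Question \ref{Q} was open in each of the other four cases. It is a question about algebraic subgroups of a torus. The points $z=(e^{i\theta_e})_e$ lie on a hypersurface of $G_m^6$, and by the Schl\"afli formula $\ell$ is its normal vector in logarithmic coordinates. Thus a tetrahedron is rectifiable exactly when this hypersurface is tangent at $z$ to an algebraic subgroup. Tangencies of this kind have been treated for curves, by March\'e and Maurin \cite{mm} and by Ballini, Capuano and Ottolini \cite{bco}, and for one-parameter subgroups, by Amoroso, Sombra and Zannier \cite{asz}. In our situation the intersections usually have positive dimension, and Habegger's bounded height theorem \cite{hab} does not apply to them.

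We follow an idea of Jeon \cite{jeon}, who bounded the heights of Dehn filling points on varieties for which Habegger's theorem may say nothing. Jeon keeps the outline of Habegger's proof: approximation of the subgroup by members of a finite set, a lower bound for the height of a monomial, and descent. But he runs it only over the subgroups which occur in the geometric problem, and obtains the lower bound from the local geometry at one distinguished point, the complete structure. Here the subgroups are the tangent ones, and the part of the complete structure is played by the flat tetrahedra, where every $z_e$ equals $\pm1$. Our lower bound is proved differently, by the product formula, and it has an error term which is logarithmic in the size of the subgroup.

For a subspace $V\subset\Q^6$, let $H(V)$ be the least $H\geq1$ such that $V$ has a basis of integer vectors with entries of absolute value at most $H$. Let $h$ be the absolute logarithmic Weil height.

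\begin{theorem}\label{height}
There are a constant $C$ and a finite set $\mathcal U$ of subspaces of $\Q^6$ with the following property. For every rectifiable tetrahedron with algebraic edge lengths, one of which is $1$, either $h(\ell)\leq C\log 2H(R)$, or there is $U\in\mathcal U$ with $U\subset R$ and $\ell\in U_\R$.
\end{theorem}

That a logarithmic bound is useful for tangencies was seen in \cite{cs}, following a suggestion of Dill and Habegger, and in \cite{bco}. Combining it with the point counting strategy of Pila and Zannier \cite{pz}, we obtain our main results.

\begin{theorem}\label{finite}
There are finitely many subgroups $\Lambda_1,\dots,\Lambda_N$ of $\Z^6$ such that a tetrahedron is rectifiable if and only if
\begin{equation}\label{system}
\ell\in\Lambda_\R\quad\text{and}\quad n\cdot\theta\in2\pi\Z\ \text{ for all } n\in\Lambda
\end{equation}
holds for some $\Lambda\in\{\Lambda_1,\dots,\Lambda_N\}$.
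\end{theorem}

\begin{theorem}\label{dim}
For every subgroup $\Lambda\subset\Z^6$, the similarity classes of tetrahedra satisfying \eqref{system} form a semialgebraic set of dimension at most one.
\end{theorem}

A \emph{one-parameter family} means a semialgebraic arc in the five-dimensional space of edge lengths modulo scaling. The two theorems answer Question \ref{Q}:

\begin{corollary}\label{main}
Up to similarity, the rectifiable tetrahedra consist of finitely many one-parameter families and finitely many sporadic examples.
\end{corollary}

A convex polyhedron whose congruent copies tile $\R^3$ is scissors congruent to a cube \cite{deb, lm}. Hence:

\begin{corollary}
The similarity classes of tetrahedra which tile $\R^3$, face-to-face or not, lie on finitely many algebraic curves.
\end{corollary}

We do not determine the list of families and sporadic examples, and we give no explicit bound for $N$.

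Section \ref{key} contains the facts about tetrahedra that we need. Theorems \ref{height}, \ref{finite} and \ref{dim} are proved in Sections \ref{sh}, \ref{sf} and \ref{sd}. Theorem \ref{KKPR}, whose proof is computer assisted, is used only at the end of Section \ref{sd}.

\section{Key Lemma}\label{key}

Let $\mathcal T\subset\R^6$ be the connected open cone of edge lengths of tetrahedra. Write
\[
(a,b,c,a',b',c')=(\ell_{34},\ell_{24},\ell_{23},\ell_{12},\ell_{13},\ell_{14}).
\]
The faces are $abc$, $ab'c'$, $a'bc'$, $a'b'c$. The function $D=144\,\mathrm{vol}^2$ is the sextic
\begin{align*}
D={}&a^2a'^2(b^2+b'^2+c^2+c'^2-a^2-a'^2)\\
&+b^2b'^2(a^2+a'^2+c^2+c'^2-b^2-b'^2)\\
&+c^2c'^2(a^2+a'^2+b^2+b'^2-c^2-c'^2)\\
&-a^2b^2c^2-a^2b'^2c'^2-a'^2b^2c'^2-a'^2b'^2c^2 .
\end{align*}
It belongs to the ideal $(p^2,q^2,r^2)$ for every face $pqr$. Put $w=12\,\mathrm{vol}$, and let $f_1,\dots,f_4$ be four times the areas of the faces. We recall two classical formulas. If the edge $e$ lies on the faces $j$ and $k$, and $e'$ is the opposite edge, then
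\begin{equation}\label{z}
z_e=e^{i\theta_e}=\frac{P_e+2i\ell_ew}{f_jf_k},\qquad P_e=\frac{\partial D}{\partial(\ell_{e'}^2)} .
\end{equation}
The second is the Schl\"afli formula
\begin{equation}\label{sch}
\sum_e\ell_e\,\frac{dz_e}{z_e}=0 .
\end{equation}

A \emph{face vector} is an element of $\Z^6$ with entries $\pm1$ on the three edges of a face and $0$ elsewhere. A \emph{vertex vector} is defined in the same way, using the three edges at a vertex. We count these vectors up to sign, so there are sixteen of each kind. A face vector $\alpha$ is also regarded as the linear form $\alpha(\ell)=\alpha\cdot\ell$, called a \emph{face form}. By Heron's formula, $f_j^2$ is up to sign the product of the four forms of the face $j$.

For a face vector $\alpha$ and a vertex vector $\tau$ we have $\alpha\cdot\tau\in\{0,\pm2\}$. We call them \emph{incident} if $\alpha\cdot\tau\neq0$, and we put $B_\tau=\{\alpha:\alpha\cdot\tau=2\}$. Suppose that $\tau$ has entries $\epsilon_1,\epsilon_2,\epsilon_3$ on edges of lengths $l_1,l_2,l_3$, and let $l_{jk}$ be the third side of the face containing $l_j$ and $l_k$. Then $B_\tau$ consists of the six linearly independent forms $\epsilon_jl_j+\epsilon_kl_k\pm l_{jk}$. As usual, $z^n=\prod z_e^{n_e}$.

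\begin{lemma}\label{cag}
For every vertex vector $\tau$,
\begin{equation}\label{id}
\frac{(z^\tau+1)^2}{4z^\tau}=\frac{D(\ell)}{\prod_{\alpha\in B_\tau}\alpha(\ell)} .
\end{equation}
\end{lemma}
\begin{proof}
Let $u_1,u_2,u_3$ be the unit vectors along the three edges. Consider the spherical triangle with vertices $\epsilon_ju_j$, with sides $\gamma_{jk}$ and area $E$. Its angles are either the three dihedral angles, or one of them and the supplements of the other two. In both cases $\sin^2(E/2)=\cos^2(\tau\cdot\theta/2)$, which is the left side of \eqref{id}. Cagnoli's formula of spherical trigonometry and the law of cosines give
\[
\sin^2\frac E2=\frac{\det(u_1,u_2,u_3)^2}{16\prod\cos^2(\gamma_{jk}/2)},\qquad
\cos^2\frac{\gamma_{jk}}2=\frac{(\epsilon_jl_j+\epsilon_kl_k)^2-l_{jk}^2}{4\epsilon_j\epsilon_kl_jl_k}.
\]
Since $l_1l_2l_3\,|\det(u_1,u_2,u_3)|=6\,\mathrm{vol}$, the identity follows.
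\end{proof}

The polynomial $D$ has a known symmetry of type $D_6$, which extends the Regge symmetries (compare \cite[Section 4]{kkpr}). To exhibit it, put
\[
(m_1,\dots,m_6)=(a+a',\,a-a',\,b+b',\,b-b',\,c+c',\,c-c').
\]
Substitution gives
\[
32D=-\sum_j m_j^6+\sum_{j\neq k}m_j^4m_k^2-2\sum_{j<k<l}m_j^2m_k^2m_l^2-16\,m_1\cdots m_6 .
\]
The face forms are the forms $\frac12(\pm m_1\pm\dots\pm m_6)$ with an even number of minus signs. The vertex vectors are the points $m\in\{\pm1\}^6$ with an odd number of minus signs. So the group $W$ of permutations and even sign changes of the $m_j$ preserves $D$, both kinds of vectors, and the inner product. It is transitive on pairs of distinct face forms.

If $a+b+c=0$, then $D=-(abc+aa'^2+bb'^2+cc'^2)^2$. In other words,
\begin{equation}\label{cubic}
D=-\frac1{36}\Big(\sum m_j^3\Big)^2\qquad\text{when }\sum m_j=0 .
\end{equation}
On this hyperplane the other fifteen face forms become $\pm(m_j+m_k)$. If also $m_1+m_2=0$, then \eqref{cubic} becomes
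\begin{equation}\label{three}
D=-\tfrac14(m_3+m_4)^2(m_3+m_5)^2(m_3+m_6)^2 .
\end{equation}
Put
\[
\Pi=\{a=b=c=0\}=\{m_1+m_2=m_3+m_4=m_5+m_6=0\}.
\]
The four forms of the face $abc$ vanish on $\Pi$. Up to sign, those of the other three faces restrict to $b'\pm c'$, $a'\pm c'$ and $a'\pm b'$ respectively. The points of $\Pi$ with $a',b',c'\in\{\pm1\}$ are vertex vectors. From \eqref{three} and the transitivity of $W$ we get:

\begin{lemma}\label{sing}
If $D$ and two distinct face forms vanish on a linear subspace of $\C^6$, then this subspace is contained in a $W$-image of $\Pi$.
\end{lemma}

A \emph{flat} is a subspace of $\Q^6$ defined by the vanishing of a (possibly empty) set of face forms. The next lemma is the key to the height bound.

\begin{lemma}\label{flat}
Let $\Gamma$ be a flat. Suppose that $\dim\Gamma\geq3$, or that $\dim\Gamma=2$ and $D$ vanishes identically on $\Gamma$. Then $\Gamma$ is spanned by vertex vectors.
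\end{lemma}
\begin{proof}
In the second case we may assume $\Gamma\subset\Pi$, by Lemma \ref{sing}. Then $\Gamma$ is defined in $\Pi$ by an equation such as $b'=\pm c'$, so it contains two independent vertex vectors.

For the first case we count. A face vector is incident with six vertex vectors, and two distinct face vectors have exactly two of these in common. Indeed, if they belong to different faces, there is one at each end of the common edge. If they belong to the same face, we may suppose that they agree on two edges, and there are two at the vertex where these edges meet. Exchanging every edge with its opposite exchanges the two kinds of vectors, so two distinct vertex vectors also have exactly two incident face vectors in common. Hence three distinct face vectors have at most one incident vertex vector in common. By inclusion and exclusion, a flat of dimension $6,5,4,3$ contains at least $16,10,6,3$ vertex vectors respectively.

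The Gram matrix $G$ of $t$ distinct vertex vectors has diagonal entries $3$ and other entries $\pm1$. So
\[
\operatorname{rank}G\geq\frac{(\operatorname{tr}G)^2}{\operatorname{tr}G^2}=\frac{9t}{t+8}.
\]
For $t=16,10,6,3$ the rank is therefore at least $6,5,4,3$.
\end{proof}

Finally, we pass to complex tetrahedra. Consider the variety with coordinates $\ell,w,f_1,\dots,f_4$ defined by $\ell_{12}=1$, $w^2=D$, Heron's formulas for the $f_j^2$, and $wf_1f_2f_3f_4\neq0$. It is a finite \'etale cover of an open subset of $\mathbb A^5$. The real tetrahedra with $\ell_{12}=1$ form a connected open subset of its real points. They are therefore Zariski dense in one irreducible component $X$, which is defined over a number field $F$ containing $i$. Formula \eqref{z} defines invertible regular functions $z_e$ on $X$, and the identities \eqref{sch} and \eqref{id} hold on all of $X$.

For $x\in X(\C)$, with associated vectors $\ell$ and $z$, we put
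\[
\Lambda(x)=\{n\in\Z^6:z^n=1\},\qquad R(x)=\Lambda(x)_\Q .
\]

\section{Proof of Theorem \ref{height}}\label{sh}

We prove the theorem in the following stronger form.

\begin{theorem}\label{height2}
There are a constant $C$ and a finite set $\mathcal U$ of subspaces of $\Q^6$ with the following property. Let $x\in X(\Qb)$, and let $V\subset R(x)$ be a subspace with $\ell\in V_\C$. Then either $h(\ell)\leq C\log2H(V)$, or there is $U\in\mathcal U$ with $U\subset R(x)$ and $\ell\in U_\C$.
\end{theorem}

The proof accounts for the places at which $D(\ell)$ is small. By the product formula they contribute at least $6h(\ell)$ in total. We will show that, unless the second alternative holds, they contribute at most $\frac{23}4h(\ell)+O(\log 2H(V))$.

By \eqref{z}, there is $C_0\geq1$ with $\sum_eh(z_e)\leq C_0(1+h(\ell))$ on $X(\Qb)$. Fix
\[
\epsilon=(88\cdot2^{16}C_0)^{-1}.
\]
We begin with the approximation step, a relative form of the one in \cite{hab, jeon}.

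\begin{lemma}\label{dir}
Let $U,\Gamma\subset\Q^6$ be subspaces, and let $\Delta\subset\Z^6$ be a lattice spanning $\Gamma$. There is a finite set $\Theta\subset\Delta\setminus U$ such that, for every subspace $R\supset U$ with $R\cap\Gamma\not\subset U$, some element of $\Theta$ is at distance less than $\epsilon$ from $R_\R$.
\end{lemma}
\begin{proof}
Let $\mathcal K$ be the compact set of unit vectors of $\Gamma_\R$ orthogonal to $\Gamma\cap U$. For $u\in\mathcal K$, Dirichlet's theorem gives an integer $q\geq1$ and $n\in\Delta$ with $|qu-n|<\epsilon$. The distance from $qu$ to $(\Gamma\cap U)_\R$ is $q$, so $n\notin U$. The same $q$ and $n$ work in a neighborhood of $u$, so finitely many $n$ suffice for all of $\mathcal K$. For $R$ as in the statement, $R\cap\Gamma$ strictly contains $\Gamma\cap U$, and so $R_\R$ meets $\mathcal K$.
\end{proof}

\begin{proposition}\label{step}
For every subspace $U\subset\Q^6$ there are a finite set $\Theta_U\subset\Z^6\setminus U$ and a constant $C_U$ with the following property. Let $x$ and $V$ be as in Theorem \ref{height2}, and suppose that
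\[
U\subset R(x),\qquad \ell\notin U_\C,\qquad \Theta_U\cap R(x)=\emptyset .
\]
Then $h(\ell)\leq C_U\log2H(V)$.
\end{proposition}
\begin{proof}
We form $\Theta_U$ by taking the following vectors for each flat $\Gamma\not\subset U$.
\begin{itemize}
\item[(i)] If $\Gamma$ is spanned by vertex vectors, take the set given by Lemma \ref{dir} for the lattice generated by the vectors $2\tau$, with $\tau\in\Gamma$ a vertex vector.
\item[(ii)] Otherwise, take one integer vector of $\Gamma\setminus U$, and an integer generator of each line in $\Gamma$ on which $D$ vanishes and which is not contained in $U$. By Lemma \ref{flat} there are finitely many such lines.
\end{itemize}

Write $h=h(\ell)$ and $H=H(V)$. Implied constants will depend only on $U$. Let $K=F(x)$. For a place $v$ of $K$, let $|\cdot|_v$ extend the standard absolute value on $\Q$, let $\|\cdot\|_v$ be the maximum norm, and put $d_v=[K_v:\Q_v]/[K:\Q]$. The symbol $\eta_v$ denotes nonnegative numbers, which may change from line to line, with
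\[
\sum_vd_v\eta_v=O(\log2H).
\]
For a homogeneous polynomial $P$ with integer coefficients and $P(\ell)\neq0$, put
\[
\lambda_v(P)=\log\frac{\|\ell\|_v^{\deg P}}{|P(\ell)|_v}.
\]
Then $\sum_vd_v\lambda_v(P)=h\deg P$, and $\lambda_v(P)\geq-\eta_v$ for fixed $P$.

Let $\mu_v=\lambda_v(D)$. For a set $A$ of face forms, let $S_A$ be the set of places $v$ such that
\[
\mu_v>0\quad\text{and}\quad A=\{\alpha:\lambda_v(\alpha)\geq\tfrac2{11}\mu_v\}.
\]
These $2^{16}$ sets are disjoint, and
\begin{equation}\label{six}
6h\leq\sum_A\sum_{v\in S_A}d_v\mu_v .
\end{equation}

Fix $A$, and let $\Gamma$ be the flat it defines. Choose $\alpha_1,\dots,\alpha_k\in A$ whose restrictions to $V$ form a basis of the linear forms on $V$ vanishing on $V\cap\Gamma$. By Cramer's rule there are $c_1,\dots,c_k\in V$, with coordinates of height $O(\log2H)$, such that $\alpha_j(c_l)=\delta_{jl}$. The vector $\ell'=\ell-\sum\alpha_j(\ell)c_j$ lies in $(V\cap\Gamma)\otimes K$, and
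\begin{equation}\label{close}
\|\ell-\ell'\|_v\leq e^{\eta_v-2\mu_v/11}\|\ell\|_v\qquad(v\in S_A).
\end{equation}
We distinguish three cases.

\medskip
\noindent\emph{Case 1: $V\cap\Gamma\subset U$.} From a fixed basis of the integral linear forms vanishing on $U$, choose a form $L$ with $L(\ell)\neq0$, the same for all $A$. Since $L(\ell)=L(\ell-\ell')$, \eqref{close} gives $\frac2{11}\mu_v\leq\lambda_v(L)+\eta_v$ on $S_A$. At all other places $\lambda_v(L)\geq-\eta_v$. So all the sets $A$ of this case together contribute at most
\[
\tfrac{11}2h+O(\log2H)
\]
to the right side of \eqref{six}.

\medskip
\noindent\emph{Case 2: $V\cap\Gamma\not\subset U$, and $\Gamma$ is not spanned by vertex vectors.} By Lemma \ref{flat}, $\dim\Gamma\leq2$. Since $R(x)$ contains none of the vectors in (ii), the space $V\cap\Gamma$ is properly contained in $\Gamma$, and it is a line $\Q p$ with $D(p)\neq0$. By Cramer's rule we may take $p\in\Z^6$ with $\log|p|=O(\log2H)$.

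For each edge $e$, the polynomial $G_e(y)=D(p)y_e^6-p_e^6D(y)$ vanishes at $\ell'$. So \eqref{close} gives
\[
|G_e(\ell)|_v\leq e^{\eta_v-2\mu_v/11}\|\ell\|_v^6\qquad(v\in S_A).
\]
Choose $e$ with $|\ell_e|_v=\|\ell\|_v$. As $|D(\ell)|_v=e^{-\mu_v}\|\ell\|_v^6$, we obtain $|D(p)|_v\leq e^{\eta_v-2\mu_v/11}$. Now $D(p)$ is a nonzero integer of height $O(\log 2H)$. Hence $A$ contributes $O(\log2H)$ to \eqref{six}.

\medskip
\noindent\emph{Case 3: $V\cap\Gamma\not\subset U$, and $\Gamma$ is spanned by vertex vectors.} Let $v\in S_A$, and let $\tau\in\Gamma$ be a vertex vector. No form of $B_\tau$ belongs to $A$, so all six satisfy $\lambda_v(\alpha)<\frac2{11}\mu_v$. As they are linearly independent, one of them satisfies $\lambda_v(\alpha)\leq\eta_v$. By \eqref{id},
\[
\log\left|\frac{4z^\tau}{(z^\tau+1)^2}\right|_v=\mu_v-\sum_{\alpha\in B_\tau}\lambda_v(\alpha)\geq\frac{\mu_v}{11}-\eta_v .
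\]
Since $|z^\tau|_v\leq e^{\eta_v}\max(1,|z^\tau+1|_v)$, it follows that
\begin{equation}\label{near}
\log^+|z^\tau+1|_v^{-1}\geq\frac{\mu_v}{22}-\eta_v .
\end{equation}

By (i) there is $n\in\Theta_U$ of the form $n=\sum_{\tau\in\Gamma}2k_\tau\tau$, with $k_\tau\in\Z$, and there is $r\in R(x)_\R$ with $|n-r|<\epsilon$. We have $z^n\neq1$, because $n\notin R(x)$. The exponents in $z^n=\prod(-z^\tau)^{2k_\tau}$ may be taken from a finite set depending only on $U$, so \eqref{near} implies
\[
\log^+|z^n-1|_v^{-1}\geq\frac{\mu_v}{22}-\eta_v\qquad(v\in S_A).
\]
Summing, and using $h(z^n-1)\leq h(z^n)+\log2$, we get the lower bound
\begin{equation}\label{low}
22\,h(z^n)\geq\sum_{v\in S_A}d_v\mu_v-O(\log2H).
\end{equation}
On the other hand, $\sum_er_e\log|z_e|_v=0$ at every place. Thus
\begin{equation}\label{up}
h(z^n)=\frac12\sum_vd_v\Big|\sum_e(n_e-r_e)\log|z_e|_v\Big|\leq\epsilon\sum_eh(z_e)\leq\epsilon C_0(1+h).
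\end{equation}
By \eqref{low}, \eqref{up} and the choice of $\epsilon$, all the sets $A$ of this case together contribute at most $\frac14h+O(\log2H)$.

\medskip
Therefore \eqref{six} gives $6h\leq\frac{11}2h+\frac14h+O(\log2H)$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{height2}]
Let $\mathcal U$ be the smallest set of subspaces which contains $0$ and which, with $U$, contains $U+\Q n$ for all $n\in\Theta_U$. Each such step raises the dimension, so $\mathcal U$ is finite. Put $C=\max_{U\in\mathcal U}C_U$. Given $x$, take $U\in\mathcal U$ maximal subject to $U\subset R(x)$. Then $\Theta_U\cap R(x)=\emptyset$. Either $\ell\in U_\C$, or Proposition \ref{step} applies.
\end{proof}

\section{Proof of Theorem \ref{finite}}\label{sf}

For a subgroup $\Lambda\subset\Z^6$, put
\[
X_\Lambda=\{x\in X(\C):\ell\in\Lambda_\C,\ z^n=1\text{ for all }n\in\Lambda\}.
\]
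This is a Zariski closed set defined over $F$, and a real tetrahedron belongs to it exactly when \eqref{system} holds. The union of all the $X_\Lambda$ is
\[
\mathcal N=\{x\in X(\C):\ell\in R(x)_\C\}.
\]
So Theorem \ref{finite} is a consequence of the following statement.

\begin{theorem}\label{closed}
The set $\mathcal N$ is the union of finitely many of the sets $X_\Lambda$.
\end{theorem}

We use four known results.
\begin{itemize}
\item[(L)] (Laurent \cite{lau}.) An irreducible subvariety of $G_m^s$ with a Zariski dense set of torsion points is a translate of a subtorus by a torsion point.
\item[(A)] (Ax \cite{ax}.) If $k:(0,1)\to\R^s$ is real analytic and semialgebraic, then the Zariski closure of the image of $\exp(2\pi ik)$ in $G_m^s$ is a translate of a subtorus.\footnote{If $r\geq 1$ integral combinations of the $k_j$ are $\Q$-linearly independent modulo constants, then by Ax's theorem they and their exponentials generate a field of transcendence degree at least $r+1$. So these exponentials are algebraically independent.}
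\item[(M)] (Masser \cite[Theorem $\mathbb G_m$]{mas}.) Let $K$ be a number field with $\omega$ roots of unity, and let $\eta$ be the least positive height of an element of $K$. If $z_1,\dots,z_6\in K^*$ have heights at most $B$, where $B\geq\eta$, then their lattice of multiplicative relations is generated by vectors of maximum norm at most $\omega(6B/\eta)^5$. Here $\omega\ll[K:\Q]^2$, and $\eta\gg[K:\Q]^{-2}$ by \cite{dob}.
\item[(HP)] (Habegger and Pila \cite[Corollary 7.2]{hp}.) Let $E_M\subset\R^s\times\R^n$ be a family of sets, with parameter $M$, which is definable in $\R_{\mathrm{an},\exp}$, and let $\delta>0$. There is a constant $c$ such that the following holds for all $M$ and all $T\geq1$. Let $\Sigma\subset\R^n$ have more than $cT^\delta$ elements, and suppose that for each $y\in\Sigma$ there is $k\in\Z^s$ of maximum norm at most $T$ with $(k,y)\in E_M$. Then there is a continuous path $(k(t),y(t))$, $0\leq t\leq1$, in $E_M$, real analytic on $(0,1)$, such that $k(t)$ is semialgebraic, $y(t)$ is nonconstant and $y(0)\in\Sigma$.\footnote{Analyticity uses the analytic cell decomposition of $\R_{\mathrm{an},\exp}$, proved in \cite{dm}.}
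\end{itemize}

The Schl\"afli formula enters through the next lemma.

\begin{lemma}\label{coset}
Let $Y\subset X$ be an irreducible subvariety, and let $V\subset\Q^6$ be a subspace with $\ell\in V_\C$ on $Y$. Let $n_1,\dots,n_s\in\Z^6$ be a basis of $V$, and put $\varphi=(z^{n_1},\dots,z^{n_s})$. Suppose that the closure of $\varphi(Y)$ is a translate of a subtorus $G$. Then $\ell\in V'_\C$ on $Y$, where $V'$ is spanned by those $n\in V\cap\Z^6$ for which $z^n$ is constant on $Y$.
\end{lemma}
\begin{proof}
Write $\ell=\sum y_jn_j$ with regular functions $y_j$ on $Y$. By \eqref{sch}, $\sum y_j\,d\varphi_j/\varphi_j=0$ on $Y$. On a dense open subset of $Y$, the map $d\log\varphi$ sends the tangent space onto $\operatorname{Lie}G$. So $(y_1,\dots,y_s)$ annihilates $\operatorname{Lie}G$ on this subset, and hence on all of $Y$. The annihilator of $\operatorname{Lie}G$ is spanned by the characters which are trivial on $G$.
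\end{proof}

For $U\in\mathcal U$, let $Z_U$ be the set of $x\in X(\C)$ with $U\subset R(x)$ and $\ell\in U_\C$. Let $Z$ be the Zariski closure of $\bigcup_{U\in\mathcal U}Z_U$.

\begin{lemma}\label{fam}
The set $Z$ is contained in a finite union of sets $X_\Lambda$. Moreover, $Z$ contains every component of positive dimension of every $X_\Lambda$.
\end{lemma}
\begin{proof}
Let $Y$ be a component of $Z$. Then $Y\cap Z_U$ is dense in $Y$ for some $U\in\mathcal U$, so $\ell\in U_\C$ on $Y$. By (L), Lemma \ref{coset} applies with $V=U$. For $n\in V'\cap\Z^6$, the constant value of $z^n$ on $Y$ is a root of unity, since $Y$ meets $Z_U$. So $Y\subset X_\Lambda$ for a subgroup $\Lambda$ of finite index in $V'\cap\Z^6$.

Now let $Y$ be a component of positive dimension of some $X_\Lambda$. One of the $\ell_e$ is nonconstant on $Y$, so the points of $Y(\Qb)$ with $h(\ell)>C\log2H(\Lambda_\Q)$ are Zariski dense in $Y$. By Theorem \ref{height2} with $V=\Lambda_\Q$, they lie in $Z$. Thus $Y\subset Z$.
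\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
By Lemma \ref{fam}, it suffices to show that $\mathcal N\setminus Z$ is finite. Let $x\in\mathcal N\setminus Z$. By the same lemma, $x$ is an isolated point of every $X_\Lambda$ containing it. In particular $x$ is algebraic. Put $d=[F(x):F]$ and $h=h(\ell)$. All constants below are independent of $x$.

By (M), $H(R(x))\ll d^{12}(1+h)^5$. By Theorem \ref{height2}, $h\leq C\log2H(R(x))$. Together these give
\begin{equation}\label{hd}
h\ll\log2d .
\end{equation}
By Northcott's theorem, it remains to bound $d$.

Let $V\subset R(x)$ be the smallest subspace of $\Q^6$ with $\ell\in V_\C$, and let $s=\dim V$. The space $V_\C$ has a basis consisting of Galois conjugates of $\ell$, so its Pl\"ucker vector has projective height at most $sh+\log s!$. By Cramer's rule, $H(V)\leq720e^{6h}$. Multiply a corresponding basis by the number of roots of unity in $F(x)$. In view of \eqref{hd}, we obtain an integer $s\times6$ matrix $M$, with entries at most $(2d)^\kappa$ in absolute value for a constant $\kappa>0$, whose rows lie in $\Lambda(x)$ and form a basis of $V$. Let $\Lambda$ be the group generated by these rows, and let $\varphi$ be the corresponding map of Lemma \ref{coset}.

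Let $\operatorname{Log}$ be the coordinatewise logarithm with imaginary parts in $[0,2\pi)$. Let $E_M$ be the set of $(k,y)\in\R^s\times X(\C)$ such that $\ell(y)$ lies in the complex row space of $M$ and
\[
M\operatorname{Log}z(y)=2\pi ik .
\]
As $M$ varies over all real $s\times6$ matrices, these sets form a family definable in $\R_{\mathrm{an},\exp}$. Let $\Sigma$ be the set of the $d$ conjugates of $x$ over $F$. Each $y\in\Sigma$ is an isolated point of $X_\Lambda$, and $(k,y)\in E_M$ for some $k\in\Z^s$ of maximum norm at most $T=6(2d)^\kappa$.

Apply (HP) with $\delta=1/(2\kappa)$. If $d$ is large enough, we get a path $(k(t),y(t))$. Let $Y\subset X$ be the Zariski closure of $y((0,1))$. It is irreducible because the path is analytic. It has positive dimension, it contains $y(0)\in\Sigma$, and $\ell\in V_\C$ on it. Since $\varphi(y(t))=\exp(2\pi ik(t))$, the closure of $\varphi(Y)$ is a translate of a subtorus by (A). Lemma \ref{coset} gives $\ell(y(0))\in V'_\C$.

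But $y(0)$ is conjugate to $x$, so the minimality of $V$ forces $V'=V$. Hence $\varphi$ is constant on $Y$, with value $\varphi(y(0))=1$, and so $Y\subset X_\Lambda$. This is impossible, since $y(0)$ is isolated in $X_\Lambda$. Therefore $d$ is bounded.
\end{proof}

\section{Proof of Theorem \ref{dim}}\label{sd}

The main point is to exclude families which fill an open subset of a projective plane of edge lengths.

\begin{proposition}\label{plane}
Let $U\subset\Q^6$ have dimension $3$. There is no nonempty open subset of $U_\R\cap\mathcal T$ on which $u\cdot\theta$ is constant for all $u\in U$.
\end{proposition}

Suppose that there is such a subset. By analyticity, the functions $u\cdot\theta$ are constant on a whole component $\Omega$ of $U_\R\cap\mathcal T$. Neither $D$ nor any face form vanishes identically on $U$. So each face form defines a line in the plane $\mathbb P(U_\C)$. We call these the \emph{face lines}. The \emph{weight} of a face line is the number of face forms defining it.

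\begin{lemma}\label{four}
Under this assumption the following hold.
\begin{itemize}
\item[(i)] $U$ contains no vertex vector.
\item[(ii)] $D$ vanishes on every face line of weight $1$.
\item[(iii)] If $\alpha,\alpha'$ define a face line of weight $2$, with signs chosen so that $\alpha\cdot\alpha'=1$, then $\alpha+\alpha'$ vanishes on $U$.
\item[(iv)] $D$ vanishes on at least one face line.
\end{itemize}
\end{lemma}
\begin{proof}
(i) If $\tau\in U$, then $z^\tau$ is constant on $\Omega$. By \eqref{id}, $D$ is a nonzero constant multiple of $\prod_{\alpha\in B_\tau}\alpha$ on $U$. But at the point $\tau$ the product is nonzero, while $D(\tau)=0$.

For (ii) and (iii), fix a face line. Let $\mu$ be the order of $D$ along it, and let $s_\tau$ be the number of forms of $B_\tau$ defining it. The functions $z_e$ on $\Omega$ generate a finite extension of the function field of $\mathbb P(U_\C)$. Extend the order of vanishing along the line to this field, and put $y=(\operatorname{ord}z_e)_e\in\Q^6$. Then $y$ is orthogonal to $U$, and \eqref{id} gives
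\begin{equation}\label{ord}
|\tau\cdot y|=\max(0,s_\tau-\mu)\quad\text{for all vertex vectors }\tau .
\end{equation}

(ii) Suppose that the line is defined only by $\alpha$, and that $\mu=0$. By \eqref{ord} and Lemma \ref{flat}, $y$ is a nonzero multiple of $\alpha$. So $\alpha$ vanishes on $U$, which is false.

(iii) By Lemma \ref{sing}, $\mu=0$. By \eqref{ord} and Lemma \ref{flat}, $y=t\alpha+t'\alpha'$. Taking $\tau$ incident with only one of the two forms gives $|t|=|t'|=\frac12$. If $\tau$ is incident with both, then $\tau\cdot\alpha=\tau\cdot\alpha'$, because $|\tau\cdot(\alpha-\alpha')|\leq2\sqrt3<4$. As $|\tau\cdot y|=2$, we get $t=t'$.

(iv) The image of $\Omega$ in $\mathbb P(U_\R)$ is open, and it is bounded in the chart $\sum\ell_e=1$. So it has infinitely many boundary points, and $D$ vanishes at all of them. It is enough to show that each lies on a face line.

Suppose that no face form vanishes at the boundary point $p$. Near $p$ in $\R^6$, all edge lengths and face areas are positive, and $\mathcal T$ is given by $D>0$. By \eqref{z}, $\theta$ extends continuously to the hypersurface $D=0$ near $p$, with a constant value $\theta^0\in\{0,\pi\}^6$. It also follows from \eqref{z} that $\partial D/\partial\ell_{12}=2\ell_{12}P_{34}$ is nonzero at $p$. Put $\Phi=\ell\cdot(\theta-\theta^0)$. Then $\Phi$ vanishes on this hypersurface, and by \eqref{sch}
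\[
\partial\Phi/\partial\ell_{12}=\theta_{12}-\theta^0_{12}\neq0\quad\text{on }\mathcal T .
\]
Every point of $\mathcal T$ near $p$ is joined to the hypersurface by a short segment in $\mathcal T$ in the $\ell_{12}$-direction. So $\Phi$ has no zero in $\mathcal T$ near $p$. But on $\Omega$ the vector $\theta-\theta^0$ is orthogonal to $U$, so $\Phi=0$ on $\Omega$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{plane}]
We use only (i)--(iv) and the fact that $D$ and the face forms are nonzero on $U$. These properties are preserved when $U$ is replaced by a $W$-image.

\medskip
\noindent\emph{Case 1: some face line $E$ lies in a $W$-image of $\Pi$.} We may assume that it lies in $\Pi$. The forms of the face $abc$ define $E$. By (i), no other face form vanishes on $E$. Forms from two of the other three faces have no common zero on $E$, since at such a zero $a'^2=b'^2=c'^2$, contrary to (i). Hence forms from different faces define different lines.

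Consider a face $pqr$. If three of its forms define the same line, then $p,q,r$ vanish on that line, and $D$ vanishes on it to order at least $2$. Otherwise its lines have weight $1$ or $2$. They cannot be two lines of weight $2$. Indeed, after renaming, these would be given by $p+q\pm r$ and $p-q\pm r$. Then (iii) would give $p=q=0$ on $U$, and the two lines would coincide. So at least two of them have weight $1$, and $D$ vanishes on both by (ii).

Thus each of the four faces accounts for a factor of degree at least $2$ of $D|_U$, and these factors are pairwise coprime. This is impossible, since $D$ has degree $6$.

\medskip
\noindent\emph{Case 2: no face line lies in a $W$-image of $\Pi$.} By (iv) and Lemma \ref{sing}, there is a face line of weight $1$. Let $E$ be any such line. We may assume that its form is $\frac12\sum m_j$. By (ii) and \eqref{cubic}, $\sum m_j^3=0$ on $E$. Each of the fifteen sums $m_j+m_k$ vanishes at exactly one point of $E$. By \eqref{three}, at this point the six coordinates split into three pairs with sum zero.

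No fourth sum vanishes there. Otherwise, up to permutation, the point is $(s,-s,s,-s,t,-t)$, and $s^2\neq t^2$ by (i). If $m'$ is another point of $E$, then $\sum m'_j=0$, and differentiating the cubic along $E$ gives $\sum m_j^2m'_j=0$. Hence $(t^2-s^2)(m'_5+m'_6)=0$. So $m_5+m_6$ vanishes on $E$, although $E$ has weight $1$.

The other fifteen face forms therefore split into five triples, which vanish at five distinct points of $E$. Each triple, together with the form of $E$, is a $W$-image of the four forms of a face. Forms from different triples define different lines. The forms of one triple do not all define the same line, since the form of $E$ is in their span. So every triple gives a line of weight $1$. By (ii) there are at most six lines of weight $1$. Hence there are exactly six, and every triple gives one line of weight $1$ and one of weight $2$.

Let $L_1,\dots,L_6$ be the restrictions to $U$ of the six forms of weight $1$. Since $E$ was arbitrary, each line of weight $2$ matches these forms in three pairs, two forms being matched when their lines meet on it. Moreover, every pair occurs in some matching. If $L_j,L_k$ are matched, then the four forms vanishing at their common zero can be written as $p+q\pm r$, which define the line of weight $2$, and $p-q\pm r$. By (iii), $p+q=0$ on $U$. So $r|_U$ depends, up to sign, only on the line of weight $2$, and
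\[
\pm L_j\pm L_k=2r|_U
\]
for suitable signs. Now take any four of the six forms, and a matching in which the remaining two are paired. Comparing its other two pairs, we obtain a linear relation among the four forms with coefficients $\pm1$.

Modulo $2$, the coefficient vectors of these fifteen relations are all the vectors of $\mathbb F_2^6$ with four nonzero entries. These span a space of dimension $5$. So the relations have rank at least $5$ over $\Q$, and the $L_j$ are all proportional. This is impossible, since they define distinct lines.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dim}]
By \eqref{z}, the set of $\ell\in\mathcal T$ with $\ell_{12}=1$ satisfying \eqref{system} is semialgebraic. If its dimension is at least $2$, it contains a connected real analytic surface $S$. Put $U=\Lambda_\Q$. Since $S\subset U_\R$ and $\ell_{12}=1$ on $S$, we have $\dim U\geq3$. The functions $n\cdot\theta$, for $n\in\Lambda$, are constant on $S$ with values in $2\pi\Z$. So $\theta/\pi$ maps $S$ into an affine subspace of dimension $6-\dim U$ defined over $\Q$. This map is continuous and injective, because the dihedral angles determine a tetrahedron up to similarity. Hence $\dim U\leq4$.

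If $\dim U=3$, the cone over $S$ is open in $U_\R$, contrary to Proposition \ref{plane}. If $\dim U=4$, the image of $S$ is open in an affine plane defined over $\Q$. Its rational points are not covered by finitely many lines, contrary to Theorem \ref{KKPR}.
\end{proof}

\end{document}
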